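\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hX}{\hat{X}}
\newcommand{\hY}{\hat{Y}}
\newcommand{\hC}{\hat{C}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hK}{\hat{K}}
\newcommand{\LP}{{\tt ActLP}}

\title{Superlinear integrality gaps and tight rounding\\ for node-connectivity network design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The node-connectivity survivable network design problem asks for a cheapest subgraph that joins each of $d$ demand pairs by a prescribed number, at most $k$, of inner disjoint paths. The integrality gap of its standard linear programming relaxation was known to be $\tilde\Omega(k^{1/3})$. We prove that it is superlinear in $k$: at least $k^{3/2-o(1)}$ with edge weights, and at least $k^{2-o(1)}$ with node weights. Both bounds hold already for subset $k$-connectivity.

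The exponent $2$ is tight for node weights. We give a rounding algorithm with ratio $O(k^2\log k\log^3(kd))$, or $O(k^2\log^2k\log d)$ when all requirements are equal. It applies to the more general prize-collecting network activation problem, for which the previous ratio was $O(k^5\log^2|V|)$.
\end{abstract}

\section{Introduction}

\subsection{Problem}

Let $G=(V,E)$ be a simple undirected graph, and let $\{s_1,t_1\},\ldots,\{s_d,t_d\}$ be \emph{demand pairs} with positive integer requirements $r_1,\ldots,r_d\le k$. Their nodes are called \emph{terminals}. The \emph{connectivity} of a pair is the maximum number of inner disjoint paths between its nodes. In the \emph{survivable network design problem} (SNDP), either the edges or the nodes have non-negative weights. The task is to find a subgraph of minimum weight in which each pair $i$ has connectivity at least $r_i$. In \emph{subset $k$-connectivity}, every two terminals form a pair with requirement $k$.

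The \emph{network activation problem} contains both kinds of weights. Its input includes a finite set $W\ni0$ of non-negative levels and, for each edge $uv$, a monotone predicate $\psi^{uv}$ on $W\times W$. An assignment $w\colon V\to W$ costs $w(V)=\sum_vw(v)$ and activates the set $E_w$ of edges $uv$ for which $\psi^{uv}(w(u),w(v))$ holds. In the \emph{prize-collecting} version (PCNAP), pair $i$ has a penalty $\pi_i$, paid if its connectivity in $(V,E_w)$ is below $r_i$. The objective is cost plus penalties. Node weights are the case where an edge is activated when both ends have levels at least their weights. Edge weights reduce to node weights by subdividing the edges.

With edge weights, the edge- and element-connectivity analogues of the SNDP have relaxations of integrality gap two. We ask how the gap grows with $k$ for node-connectivity. Throughout, $2\le k\le|V|$ and $d\ge2$.

\subsection{Related work}

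The factor two is due to Jain~\cite{Jain} for edge-connectivity and to Fleischer, Jain, and Williamson~\cite{FJW} for element-connectivity. For the edge-weighted SNDP, Chuzhoy and Khanna~\cite{CK} obtained ratio $O(k^3\log|V|)$ by solving element-connectivity instances on random subsets of the terminals. It is still reported as the best known ratio in~\cite{LMT}. Nutov~\cite{Nutov,Erratum} gave $O(k^4\log^2|V|)$ for node weights. Panigrahi~\cite{Panigrahi} introduced network activation. Fukunaga~\cite{Fukunaga}, whose paper is our starting point, gave $O(k^5\log|V|\log(kd))$ for the PCNAP.

Important edge-weighted special cases have ratios nearly linear in $k$, even relative to the standard relaxation. Nutov obtained $O(k\log k)$ for uniform rooted requirements~\cite{Nutov,Erratum} and for subset $k$-connectivity with at least $2k$ terminals~\cite{NutovSubset}. The best lower bound we know of on the gap of the general problem is $\tilde\Omega(k^{1/3})$, by Chakraborty, Chuzhoy, and Khanna~\cite{CCK}. These results left room for a gap of $O(k\log k)$ in general.

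\subsection{Our results}

We prove that the gap is at least $k^{3/2-o(1)}$ for edge weights and $k^{2-o(1)}$ for node weights (Theorem~\ref{thm.gap}). The instances are of subset $k$-connectivity with at most $k$ terminals. In particular, the bound of~\cite{NutovSubset} on the gap fails without an assumption on the number of terminals.

We then round a relaxation of the PCNAP with ratio $O(k^2\log k\log^3(kd))$, and with ratio $O(k^2\log^2k\log d)$ for equal requirements (Theorem~\ref{thm.main}). This determines the exponent of $k$ in the integrality gap for node weights and for activation. Table~\ref{table} compares the bounds.

\begin{table}[h]
\centering
\caption{Bounds for node-connectivity. Our ratio $O(k^2\log k\log^3(kd))$ holds in every row.}
\label{table}
\begin{tabular}{llll}
\toprule
 & previous ratio & previous gap & new gap\\
\midrule
edge-weighted SNDP & $O(k^3\log|V|)$ \cite{CK} & $\tilde\Omega(k^{1/3})$ \cite{CCK} & $k^{3/2-o(1)}$\\
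node-weighted SNDP & $O(k^4\log^2|V|)$ \cite{Nutov} & $\tilde\Omega(k^{1/3})$ \cite{CCK} & $k^{2-o(1)}$\\
PCNAP & $O(k^5\log^2|V|)$ \cite{Fukunaga} & & $k^{2-o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

The gap instances have $2^{k^{1-o(1)}}$ nodes. They therefore limit guarantees stated in terms of $k$ and $d$, but they do not exclude a guarantee such as $O(k\log^c|V|)$. They are not hardness results. For edge weights, the exponent remains undetermined between $3/2$ and $2$.

\subsubsection*{Multiplying two gaps}
The lower bound combines two effects. First, a fractional solution can spread itself over about $k$ parallel tracks, of which an integral solution must complete a constant fraction. Second, about $k$ different flows can share one hypercube, while paths can hardly share it. This loses a factor $\sqrt k$ for edges and $k$ for nodes. A direct product of these constructions would need connectivity $k^2$. We arrange the hypercubes along a Ruzsa--Szemer\'edi type graph, so that $k^{2-o(1)}$ crossings of hypercubes are attached to only $k$ nodes without interfering.

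The geometric construction is in the style of Behrend~\cite{Behrend} and of Alon, Moitra, and Sudakov~\cite{AMS}. We simulate directed edges as Lando and Nutov~\cite{LN} do, and we block nodes by paths of weight zero as in~\cite{KKL,CCK}.

\subsubsection*{Shrinking a transversal}
The algorithm maintains a node set that meets every deficient cut, and it uses the size of this set as a potential. The cuts that contain exactly one of these nodes are covered by about $k^2$ ring families per node. We find these families by the terminal sampling of~\cite{CK}, but replace the union bound over all separators, which costs a third factor $k$, by a structural argument. Deciding conflicts from the boundaries of extreme cuts comes from~\cite{Nutov}, and transversals are used in~\cite{NutovSubset}. Expensive nodes are shared between families, like the heads of the spiders in~\cite{KR,Fukunaga}.

\subsection{Roadmap}
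Section~\ref{sec.pre} defines the standard relaxation and collects facts on bisets. Section~\ref{sec.gap} proves the lower bounds. Section~\ref{sec.lp} gives the relaxation of the PCNAP, Section~\ref{sec.rings} constructs the ring families, and Section~\ref{sec.alg} completes the algorithm. Section~\ref{sec.con} lists open questions.

\section{Preliminaries}\label{sec.pre}

\subsection{The standard relaxation}

The \emph{standard LP} for the SNDP has a variable $x_e\in[0,1]$ for each weighted element $e$, which is an edge or a node. Variables of terminals are fixed to one. For each $i$, there must be an $s_i$--$t_i$ flow of value $r_i$ in which every edge and every inner node carries at most one unit, and at most $x_e$ if it has a variable $x_e$. The objective is the total weight of $x$. For edge weights, this is equivalent to the set-pair relaxation of Frank and Jord\'an~\cite{FJ} by the max-flow min-cut theorem.

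\subsection{Tight bisets}

A \emph{biset} is a pair $\hX=(X,X^+)$ with $X\subseteq X^+\subseteq V$. We call $X$ its \emph{inner part}, $X^+$ its \emph{outer part}, $\Gamma(\hX)=X^+\setminus X$ its \emph{boundary}, and $X^*=V\setminus X^+$ its \emph{far side}. Inclusion, intersection, and union are componentwise, and $\hX\setminus\hY=(X\setminus Y^+,X^+\setminus Y)$. A \emph{ring} is a family closed under intersection and union. An edge \emph{crosses} $\hX$ if it joins $X$ and $X^*$. An edge that crosses $\hX\cap\hY$, $\hX\cup\hY$, or $\hX\setminus\hY$ also crosses $\hX$ or $\hY$.

Fix a subgraph $H$. The \emph{order} of $\hX$ is $|\Gamma(\hX)|$ plus the number of edges of $H$ that cross $\hX$. The order is submodular and posimodular. That is, the sum of the orders of $\hX,\hY$ is at least that of $\hX\cap\hY,\hX\cup\hY$, and at least that of $\hX\setminus\hY,\hY\setminus\hX$.

For an ordered pair $i=(s_i,t_i)$, let $\bar i$ be its reverse and $\kappa_i$ its connectivity in $H$. By Menger's theorem, $\kappa_i$ is the minimum order of a biset with $s_i\in X$ and $t_i\in X^*$. Let $\T_i$ be the family of bisets attaining this minimum. Given $\kappa_i$ inner disjoint $s_i$--$t_i$ paths in $H$ and $\hX\in\T_i$, every boundary node lies on one of the paths. Each path consists of an initial part in $X$, at most one boundary node, and a final part in $X^*$.

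We call $\hX\in\T_i$ and $\hY\in\T_j$ \emph{compatible} if $s_i,t_i\notin\Gamma(\hY)$ and $s_j,t_j\notin\Gamma(\hX)$.

\begin{lemma}\label{lem.uncross}
Let $\hX\in\T_i$ and $\hY\in\T_j$.
\begin{enumerate}
\item[\rm(i)] If $s_i\in Y$ and $t_j\in X^*$, then $\hX\cap\hY\in\T_i$ and $\hX\cup\hY\in\T_j$.
\item[\rm(ii)] If $s_i\in Y^*$ and $s_j\in X^*$, then $\hX\setminus\hY\in\T_i$ and $\hY\setminus\hX\in\T_j$.
\item[\rm(iii)] If $t_i\in Y$ and $t_j\in X$, then $\hX\setminus\hY\in\T_{\bar j}$ and $\hY\setminus\hX\in\T_{\bar i}$.
\item[\rm(iv)] If $\hX,\hY$ are compatible and the hypotheses of {\rm(ii)} and {\rm(iii)} fail, then $\hX\cap\hY\in\T_i\cup\T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i)--(iii), the two new bisets separate the indicated pairs, and their orders sum to at most $\kappa_i+\kappa_j$. Hence both have minimum order.

For (iv), we may assume that the hypothesis of (i) fails both for $(\hX,\hY)$ and for $(\hY,\hX)$. If $s_i\in Y$, we obtain in turn $t_j\in X$, $t_i\in Y^*$, and $s_j\in X^*$. If $s_i\in Y^*$, we obtain in turn $s_j\in X$, $t_i\in Y$, and $t_j\in X^*$. In both cases each biset separates both pairs, so $\kappa_i=\kappa_j$. Then both bisets lie in $\T_i$ in the first case and in $\T_j$ in the second. Now apply (i) to that single pair.
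\end{proof}

By (i), $\T_i$ is a ring. We write $\hC_i$ for its minimum member. Exchanging the two sides of $\hC_i$ gives a member of $\T_{\bar i}$, so $C_i\cap C_{\bar i}=\emptyset$.

\section{Integrality gap of the standard LP}\label{sec.gap}

\begin{theorem}\label{thm.gap}
For every sufficiently large $k$, there are instances of subset $k$-connectivity with at most $k$ terminals and weights in $\{0,1\}$ on which the standard LP has integrality gap at least
\[
k^{3/2}\,2^{-O(\sqrt{\log k})}\ \text{ for edge weights},\qquad
k^{2}\,2^{-O(\sqrt{\log k})}\ \text{ for node weights}.
\]
\end{theorem}

In this section, $D$ is a large even integer, $C=2^D$, $U=\{0,\ldots,C-1\}^D$, and $N=|U|=2^{D^2}$.

\subsection{Three ingredients}

We regard the elements of $U\times U$ as edges of a bipartite graph, each with a left end and a right end.

\begin{lemma}\label{lem.rs}
There is a set of \emph{base pairs} in $U\times U$ with two partitions into matchings. The first has $m$ \emph{classes} of size $q$ each, where $m$ and $q$ are both $N2^{\pm O(D)}$ and $q\le N$. The second has at most $CN$ \emph{blocks}. For any class and any block, if $a$ is a left end in both and $b$ is a right end in both, then $(a,b)$ belongs to both. In particular, a class and a block share at most one base pair.
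\end{lemma}

\begin{proof}
Choose $\Delta>0$ such that at least $N^2/(2DC^2)$ pairs $(a,b)$ satisfy $\|a-b\|^2=\Delta$. Group these pairs by the values of $v=b-a$ and $\langle a,v\rangle$. There are at most $CN\cdot2DC^2$ groups. Put $q=\lfloor N/(8D^2C^5)\rfloor$, split each group into classes of size $q$, and discard the remainders. At least $N^2/(4DC^2)$ pairs are kept, which gives the bounds on $m$. Blocks are defined by the value of $a+b$, so there are at most $(2C)^D=CN$ of them. Classes and blocks are matchings.

Let $a,b$ be as in the statement, for a class with difference $v$ and a block with sum $z$. The class gives $\langle b-a,v\rangle=\Delta$, and hence $\|b-a-v\|^2=\|b-a\|^2-\Delta$. The block gives $\|2a-z\|^2=\|2b-z\|^2=\Delta$, and hence $\|a+b-z\|^2=\Delta-\|b-a\|^2$ by the parallelogram law. Adding the two equations shows $b=a+v=z-a$, as required.

If a class and a block shared two pairs $(a,b)$ and $(a',b')$, they would also contain $(a,b')$. This is impossible in a matching.
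\end{proof}

Let $Q$ be the hypercube graph on $\{-1,1\}^N$, with weight one either on every node or on every edge.

\begin{lemma}\label{lem.cube}
There are node sets $A_i,B_i$ of $Q$ for $i\in[N]$, and a vector $\xi$ of total weight $F$ on the weighted elements, with the following properties.
\begin{enumerate}
\item[\rm(i)] For each $i$, some random $A_i$--$B_i$ path uses each weighted element $e$ with probability at most $\xi_e\le1$.
\item[\rm(ii)] A subgraph that contains an $A_i$--$B_i$ path for $p$ indices $i$ has weight at least $\gamma p$.
\end{enumerate}
For node weights, $F=2$ and $\gamma=1$. For edge weights, $F=O(\sqrt N)$ and $\gamma=\Omega(1/\log^2N)$.
\end{lemma}

\begin{proof}
It suffices to prove (ii) for connected subgraphs.

For node weights, let $A_i=\{v:v_i=-1\}$ and $B_i=\{v:v_i=1\}$. A uniformly random edge in direction $i$ uses each node with probability $2^{1-N}$. A connected subgraph on $w$ nodes has a spanning tree with $w-1$ edges, so it varies in at most $w-1$ coordinates.

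For edge weights, let $h_1,\ldots,h_N$ be the rows of a Hadamard matrix. Define
\[
A_i=\{v:\langle h_i,v\rangle=-\sqrt N\},\qquad B_i=\{v:\langle h_i,v\rangle=\sqrt N\}.
\]
Note that $\sqrt N$ is an even integer. Walk from $-h_i$ to $h_i$ by flipping the coordinates in random order, and keep the part between $A_i$ and $B_i$. An edge whose ends agree with $h_i$ in $r$ and $r+1$ coordinates is on the full walk with probability $1/(N\binom{N-1}{r})$. On the part we keep, $|r-N/2|\le\sqrt N$, so this probability is $O(2^{-N}/\sqrt N)$. There are $N2^{N-1}$ edges, and (i) follows.

Consider a connected subgraph with $w$ edges. We may assume $w<N$, since $p\le N$. Take a walk of $2w$ moves through all its nodes, and pad it to $2N$ steps by standing still. The dyadic intervals of steps form $J=\log_2N+2$ levels. Let $u_I$ be the displacement of the walk during a dyadic interval $I$. Since $\|u_I\|^2$ is at most four times the number of moves in $I$, orthogonality gives
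\[
\sum_i\sum_I\langle h_i,u_I\rangle^2=N\sum_I\|u_I\|^2\le8wJN.
\]
If the walk meets $A_i$ and $B_i$, then $\langle h_i,\cdot\rangle$ changes by $2\sqrt N$ over a disjoint union of at most $2J$ dyadic intervals. By the Cauchy--Schwarz inequality, $\sum_I\langle h_i,u_I\rangle^2\ge2N/J$. Hence $p\le4J^2w$. (This is the usual proof of the Rademacher--Menshov inequality.)
\end{proof}

Put $\ell=\lceil\log_2q\rceil+1$, and let $T$ be a set of size $\ell q+1$.

\begin{lemma}\label{lem.perm}
There are permutations $\varphi_t^\lambda$ of $[q]$, for $t\in T$ and $\lambda\in[\ell]$, with the following property. Let $Z^1,\ldots,Z^\ell\subseteq[q]$. If for every $t\in T$ some $j\in[q]$ satisfies $\varphi_t^\lambda(j)\in Z^\lambda$ for all $\lambda$, then $\sum_\lambda|Z^\lambda|>\ell q/2$.
\end{lemma}

\begin{proof}
Choose the permutations independently at random, and fix sets with $\sum_\lambda|Z^\lambda|\le\ell q/2$. For a given $t$, a suitable $j$ exists with probability at most $q\prod_\lambda(|Z^\lambda|/q)\le q2^{-\ell}\le1/2$. So one exists for every $t$ with probability at most $2^{-\ell q-1}$. There are at most $2^{\ell q}$ choices of the sets.
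\end{proof}

\subsection{The instance}

The Bene\v{s} network~\cite{Benes} is a graph with $N$ inputs, $N$ outputs, and $O(N\log N)$ nodes and edges. Every bijection from its inputs to its outputs is realized by node-disjoint paths. A \emph{router} is a copy of this graph in which each edge is subdivided by a node, called a \emph{switch}. We index inputs and outputs by $U$, and identify $[q]$ with a subset of $U$.

\paragraph{Layers.}
For each $\lambda\in[\ell]$, layer $\lambda$ contains two routers $L_\lambda$ and $R_\lambda$, and one copy of $Q$ for each block. It also contains $2N$ edges called \emph{diodes}, whose ends are named \emph{tail} and \emph{head}.
\begin{itemize}
\item For $a\in U$, the left diode $a$ has output $a$ of $L_\lambda$ as its tail and a new node as its head.
\item For $b\in U$, the right diode $b$ has a new node as its tail and input $b$ of $R_\lambda$ as its head.
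\item If $(a,b)$ is the $i$-th pair of a block, we join the head of the left diode $a$ to all of $A_i$, and the tail of the right diode $b$ to all of $B_i$, in the cube of that block.
\end{itemize}
For $\lambda<\ell$, a further router $P_\lambda$ has the outputs of $R_\lambda$ as its inputs and the inputs of $L_{\lambda+1}$ as its outputs. A node $\alpha$ is joined to the inputs of $L_1$, and a node $\omega$ to the outputs of $R_\ell$.

\paragraph{Terminals.}
The terminals are $S\cup T$, where $S$ has one node for each class. Each terminal chooses node-disjoint paths in some of the routers and \emph{opens} the switches on these paths.
\begin{itemize}
\item Let $s\in S$ have the class $(a_1,b_1),\ldots,(a_q,b_q)$. For each $h\in[q]$, it routes input $h$ to output $a_h$ in every $L_\lambda$, and input $b_h$ to output $h$ in every $R_\lambda$.
\item For each $j\in[q]$, a terminal $t\in T$ routes input $\varphi_t^\lambda(j)$ to output $\varphi_t^{\lambda+1}(j)$ in every $P_\lambda$.
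\end{itemize}
We add the following edges.
\begin{itemize}
\item The terminals form a clique.
\item Every $s\in S$ is joined to $\alpha$ and to all heads. Every $t\in T$ is joined to $\omega$ and to all tails.
\item Each switch $u$ is joined to a new \emph{companion} $u'$. If $u$ is in some $L_\lambda$ or $R_\lambda$, then $u'$ is joined to all of $T$. In this case each $s\in S$ is joined to $u'$ if it opens $u$, and to $u$ otherwise. For switches in $P_\lambda$, the roles of $S$ and $T$ are exchanged.
\end{itemize}
The cubes keep their weights, and everything else has weight zero. The requirement is
\[
k_0=|S|+|T|+(\text{number of diodes and switches}).
\]
Thus $N\le k_0\le N2^{O(D)}$.

Fix $s\in S$ and $t\in T$. Call a switch \emph{open} if $s$ or $t$ opens it, and \emph{closed} otherwise. There are $k_0-1$ inner disjoint \emph{spare paths} from $s$ to $t$: the edge $st$, one path through each other terminal, one through each diode, and one through each companion. The last kind uses the switch exactly when the switch is closed.

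The open switches define $q$ \emph{tracks} from $\alpha$ to $\omega$. In layer $\lambda$, track $j$ uses base pair number $\varphi_t^\lambda(j)$ of the class of $s$. It passes through the left diode, the cube, and the right diode of this base pair.

\begin{lemma}\label{lem.frac}
The standard LP has value at most $\ell CNF/q$.
\end{lemma}

\begin{proof}
Put $\xi/q$ on every cube and one on all other elements.

Two terminals in $S$ have $k_0$ inner disjoint paths outside the cubes. These are their edge, one path through each other terminal, one through each head, one within each set $\{u,u'\}$, and one through $\alpha$. The same holds for $T$, with tails and $\omega$.

Let $s\in S$ and $t\in T$. Choose a uniformly random track, and cross each of its cubes by the random path of Lemma~\ref{lem.cube}. Deleting the $2\ell$ diode edges cuts the track into $2\ell+1$ pieces. Each piece starts at a neighbor of $s$ and ends at a neighbor of $t$. The pieces meet no spare path except those of these $2\ell$ diodes. Replacing these spare paths by the pieces gives $k_0$ inner disjoint paths.

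A class and a block share at most one base pair, so a given cube is used with probability at most $1/q$. The average of these path systems is the required flow.
\end{proof}

Given a subgraph, call a base pair \emph{joined in layer $\lambda$} if the subgraph contains a path between its sets $A_i$ and $B_i$ inside its cube in layer $\lambda$.

\begin{lemma}\label{lem.int}
Every feasible subgraph has weight at least $\gamma m\ell q/2$.
\end{lemma}

\begin{proof}
Fix $s\in S$ and $t\in T$. We claim that on some track, the base pair of every layer is joined. Suppose not, and let $\lambda_j$ be the first layer in which the base pair of track $j$ is not joined. Declare the following diodes \emph{reached}:
\begin{itemize}
\item the left diodes of track $j$ in layers $\lambda\le\lambda_j$, for each $j$;
\item the right diodes of track $j$ in layers $\lambda<\lambda_j$, for each $j$;
\item the right diodes that lie on no track.
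\end{itemize}
Delete the edge $st$, the other terminals, the closed switches, the companions of open switches, the tails of reached diodes, and the heads of unreached diodes. These are $k_0-1$ elements, so an $s$--$t$ path remains in the subgraph.

The remaining companions have degree at most one. Hence the interior of the path starts at $\alpha$ or at the head of a reached diode, and ends at $\omega$ or at the tail of an unreached diode. It uses no diode edge. It therefore lies either in the routers together with $\alpha$ and $\omega$, or among the cubes, left heads, and right tails of one layer.

In the routers, only the tracks remain, apart from nodes that lead nowhere. From $\alpha$, the tracks lead to left diodes of layer $1$, which are reached. From $\omega$, they lead to right diodes of layer $\ell$, which are unreached. Every other segment of a track runs from a right diode to the next left diode, and these two are both reached or both unreached. So the first alternative is impossible.

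In the second alternative, some subpath runs through a single cube, from the head of a reached left diode $a$ to the tail of an unreached right diode $b$. Both diodes lie on tracks. Thus $a$ and $b$ are ends of the class of $s$, and also of the block of the cube. By Lemma~\ref{lem.rs}, $(a,b)$ is the base pair of some track $j$ in this layer $\lambda$, and it is joined. Since $a$ is reached and $b$ is not, $\lambda=\lambda_j$. This contradiction proves the claim.

The claim holds for every $t$. By Lemma~\ref{lem.perm}, the class of $s$ has more than $\ell q/2$ joined base pairs, counted over all layers. Sum over the $m$ classes and apply Lemma~\ref{lem.cube}(ii) to each cube.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.gap}]
By Lemmas~\ref{lem.frac} and~\ref{lem.int}, the gap is at least
\[
\frac{\gamma mq^2}{2CNF}=\frac{\gamma}{F}\,N^2\,2^{-O(D)}.
\]
Given $k$, take the largest even $D$ with $k_0\le k$. Then $k=N2^{O(D)}$ and $D\le\sqrt{\log_2k}$. Add $k-k_0$ nodes joined to all terminals, at weight zero, and raise the requirement to $k$. Each new node supplies one more path in Lemma~\ref{lem.frac} and is deleted in Lemma~\ref{lem.int}, so both lemmas remain valid. The values of $F$ and $\gamma$ give the theorem.
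\end{proof}

\section{LP relaxation for the PCNAP}\label{sec.lp}

An \emph{option} is an element of $V\times W$. Let $\tilde G$ be the graph on the options in which $(u,h)$ and $(v,h')$ are adjacent if $uv\in E$ and $\psi^{uv}(h,h')$ holds.

The relaxation $\LP$ has variables $x(v,h)\ge0$ and $z_i\in[0,1]$. For each pair $i$, it also has a flow $f_i$ of value $r_iz_i$ in $\tilde G$ from the options of $s_i$ to those of $t_i$. The flow does not enter the former or leave the latter. Write $f_i(v,h)$ for the flow at an option, and $f_i(s_it_i)$ for the total flow on copies of the edge $s_it_i$. The program is
\begin{align*}
\text{minimize}\quad&\textstyle\sum_{v,h}h\,x(v,h)+\sum_i\pi_i(1-z_i)\\
\text{subject to}\quad&\textstyle\sum_hf_i(v,h)\le z_i,\quad f_i(v,h)\le x(v,h)&&\text{for }v\notin\{s_i,t_i\},\\
&f_i(v,h)\le r_i\,x(v,h)&&\text{for }v\in\{s_i,t_i\},\\
&f_i(s_it_i)\le z_i.
\end{align*}
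It has polynomial size and relaxes the PCNAP. For an SNDP instance we fix $z=1$. Every solution of the standard LP then gives a solution of $\LP$ with the same value.

Fix an optimal solution, and let $c^*=\sum_{v,h}h\,x(v,h)$. We discard the pairs with $z_i<1/2$, which at most doubles the penalty term. We initialize $w(v)$ to the largest $h$ with $\sum_{h'\ge h}x(v,h')\ge1/(32k)$, or to $0$ if there is none. This costs at most $32kc^*$. From now on, $w$ only increases.

The following notions refer to the current $w$ and to $H=(V,E_w)$. An option $(v,h)$ is \emph{unbought} if $h>w(v)$. Its \emph{price} $c(v,h)$ is $h$ if it is unbought and $0$ otherwise. A \emph{link} is an edge of $\tilde G$ whose underlying edge is not in $H$. It \emph{covers} the bisets that this underlying edge crosses. The price of a link is the sum of the prices of its ends, and $c(P)$ is the total price of a link set $P$. Raising $w$ to activate $P$ costs at most $c(P)$.

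An \emph{augmentation step with slack $\sigma\ge1$} is given some remaining pairs with $\kappa_i\le r_i-\sigma$, and it must increase the connectivity of each. We take each given pair in both orders, and drop it as soon as its connectivity increases. A biset is \emph{tight} if it lies in $\T_i$ for a pair $i$ that has not been dropped. Let $y=4x/\sigma$ on the unbought options and $y=0$ elsewhere. With $\Phi=4c^*/\sigma$, we have $\sum_oc(o)y(o)\le\Phi$.

\begin{lemma}\label{lem.y}
The following hold throughout the step.
\begin{enumerate}
\item[\rm(i)] $\sum_hy(v,h)\le1/(8k)$ for every node $v$.
\item[\rm(ii)] If a set $K$ of unbought options contains an end of every link covering a tight biset, then $y(K)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unbought options of a node have $x$-value below $1/(32k)$ in total, which gives (i).

For (ii), let the biset be in $\T_i$, and decompose $f_i$ into paths. Each boundary node and each crossing edge of $H$ carries at most $z_i$. So paths of total value at least $\sigma z_i\ge\sigma/2$ use a covering link, and hence meet $K$. The paths that start or end at an unbought option have total value at most $2k/(32k)\le\sigma/4$. The others meet $K$ at inner options, so $x(K)\ge\sigma/4$.
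\end{proof}

\section{Ring families of tight bisets}\label{sec.rings}

A \emph{transversal} is a set $R\subseteq V$ that meets the inner part of every tight biset. Fix one. For each pair $i$, choose a node $\bar\rho_i\in C_{\bar i}\cap R$; note that $\bar\rho_i\notin C_i$. For $\rho\in R$, let
\[
\G_\rho=\{\hX\text{ tight}:X\cap R=\{\rho\}\}.
\]
A pair $i$ \emph{belongs to} $\rho$ if $\hC_i\in\G_\rho$. In this case $\Pc_i=\T_i\cap\G_\rho$ is a ring with minimum $\hC_i$, and we denote its maximum by $\hM_i$. The family $\G_\rho$ is the union of these rings. For $\hX,\hY\in\G_\rho$, the inner part of $\hX\setminus\hY$ misses $R$, so this biset is not tight. Therefore,
\begin{equation}\label{eq.nodiff}
\text{the hypotheses of Lemma~\ref{lem.uncross}(ii) and (iii) fail for any two members of }\G_\rho.
\end{equation}

\subsection{Sampling}

A set $S$ of pairs belonging to $\rho$ is \emph{coherent} if all $i,j\in S$ satisfy
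\begin{equation}\label{eq.coh}
(s_i\in C_j\text{ or }s_j\in C_i)\quad\text{and}\quad(t_i\in M_j^*\text{ or }t_j\in M_i^*).
\end{equation}
For such a set, define
\[
\A(S)=\Big\{\hX\in\bigcup_{i\in S}\Pc_i:\ s_j\in X\text{ or }t_j\in X^*\text{ for every }j\in S\Big\}.
\]

\begin{lemma}\label{lem.ring}
If $S$ is coherent, then $\A(S)$ is a ring.
\end{lemma}

\begin{proof}
Let $\hX\in\Pc_i$ and $\hY\in\Pc_j$ be members. If $s_i\notin Y$ or $t_j\notin X^*$, then \eqref{eq.coh} and the definition of $\A(S)$ give $s_j\in X$ and $t_i\in Y^*$. So Lemma~\ref{lem.uncross}(i) applies in one of the two orders, and $\hX\cap\hY,\hX\cup\hY\in\Pc_i\cup\Pc_j$. Each condition ``$t_l\in X^+$ implies $s_l\in X$'' is preserved by intersection and union.
\end{proof}

A \emph{trial} puts each node into a set $U$ with probability $1/(2k)$, and each element of $R$ into a set $R_1$ with probability $1/2$, all independently. A pair $i$ belonging to $\rho$ \emph{survives} if
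\[
s_i,t_i\in U,\qquad U\cap\big(\Gamma(\hC_i)\cup\Gamma(\hM_i)\big)=\emptyset,\qquad\rho\in R_1,\qquad\bar\rho_i\notin R_1.
\]
Put $p=2^{-11}k^{-2}$. For every set $B$ of at most $5k$ nodes other than $s_i$ and $t_i$,
\begin{equation}\label{eq.prob}
\Pr[i\text{ survives and }U\cap B=\emptyset]\ge\frac1{16k^2}\Big(1-\frac1{2k}\Big)^{7k}\ge p.
\end{equation}
The survivors belonging to one $\rho$ form a coherent set. This follows by applying \eqref{eq.nodiff} to $\hC_i,\hC_j$ and to $\hM_i,\hM_j$.

A trial \emph{certifies} a coherent set $S$ belonging to $\rho$ if, for each $i\in S$, some survivor $i'$ belonging to $\rho$ has $\hC_i\subseteq\hC_{i'}$ and $\hM_i\subseteq\hM_{i'}$.

\begin{lemma}\label{lem.sep}
Suppose that one trial certifies $S$ and $S'$, which belong to distinct elements of $R$. If $i\in S$, $\hX\in\A(S)\cap\Pc_i$, and $\hY\in\A(S')$, then $\hX\setminus\hY\in\A(S)\cap\Pc_i$.
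\end{lemma}

\begin{proof}
Let $i'$ and $j'$ be survivors belonging to distinct $\rho$ and $\rho'$. The bisets $\hM_{i'}$ and $\hM_{j'}$ are compatible. Their intersection is not tight, because its inner part misses $R$. The hypothesis of Lemma~\ref{lem.uncross}(iii) would give $C_{\bar{j'}}\subseteq M_{i'}$, and hence $\bar\rho_{j'}=\rho\in R_1$, which is false. By Lemma~\ref{lem.uncross}(iv), the hypothesis of (ii) therefore holds. So $\hM_{i'}\setminus\hM_{j'}\in\T_{i'}$, and $C_{i'}\subseteq M_{j'}^*$.

By certification and symmetry, $s_l\in M_j^*$ and $s_j\in M_l^*$ for all $l\in S$ and $j\in S'$. Lemma~\ref{lem.uncross}(ii) now gives $\hX\setminus\hY\in\T_i$. This biset lies between $\hC_i$ and $\hX$, so it is in $\Pc_i$. Its inner part keeps every $s_l\in X$ with $l\in S$, and its far side contains $X^*$. Hence it lies in $\A(S)$.
\end{proof}

\subsection{The price of covering the rings}

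For an option $o$, let $c_o(P)$ be the price of a link set $P$ when $o$ is made free. For a ring $\A$ of tight bisets, let $\delta(\A)$ be the least $\delta\ge0$ for which one of the following holds:
\begin{itemize}
\item $\A$ has a cover $P$ with $c(P)\le\delta$;
\item the options $o$ for which $\A$ has a cover $P$ with $c_o(P)\le\delta$ have total $y$-value at least $1/4$.
\end{itemize}
A cover exists by Lemma~\ref{lem.y}(ii), so $\delta(\A)$ is finite.

\begin{lemma}\label{lem.pack}
If one trial certifies sets $S_1,S_2,\ldots$ belonging to distinct elements of $R$, then $\sum_l\delta(\A(S_l))\le16\Phi$.
\end{lemma}

\begin{proof}
We charge each ring to options, and then show that no option is charged three times.

\emph{Charging one ring.}
Let $\A=\A(S_l)$ have $\delta=\delta(\A)>0$. Let $\hM$ be its maximum member, and choose $i\in S_l$ with $\hM\in\Pc_i$. Fix $\kappa_i$ inner disjoint $s_i$--$t_i$ paths in $H$. A node is \emph{exceptional} if it is in $\Gamma(\hM)$, or if it is the last node in $M$ on one of these paths. There are fewer than $2k$ exceptional nodes, so their options have $y$-value at most $1/4$ by Lemma~\ref{lem.y}(i). An option $o$ is \emph{useful} if $\A$ has a cover $P$ with $c_o(P)<\delta$. The useful options have $y$-value less than $1/4$.

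Let $a(v)$ be the minimum price of a link set such that every member of $\A$ left uncovered has $v$ in its inner part. Define $b(v)$ in the same way with the outer part. Let $0\le\tau<\delta/2$. Each link set of price at most $\tau$ leaves a unique minimal member uncovered. The union of all these members is
\[
\hX_\tau=(\{v:a(v)\le\tau\},\{v:b(v)\le\tau\}),
\]
so $\hX_\tau\in\A$.

For an option $o=(v,h')$, let $g(o)$ be the minimum of $a(u)+c(u,h)$ over the links $\{(u,h),o\}$. Then $b(v)\le g(o)+c(o)$. Call $o$ \emph{pending} at time $\tau$ if
\[
\tau\in[a(v),a(v)+c(o))\cup[g(o),g(o)+c(o)).
\]
A pending option is unbought. It also has a \emph{witness}: a link set $P$ with $c_o(P)\le\tau$ such that every member left uncovered by $P$ has $v$ in its outer part.

Suppose that a link $\{(u,h),(v,h')\}$ covers $\hX_\tau$, with $a(u)\le\tau<b(v)$. If $\tau<a(u)+c(u,h)$, then $(u,h)$ is pending. Otherwise $g(v,h')\le\tau<b(v)$, and $(v,h')$ is pending. By Lemma~\ref{lem.y}(ii), the pending options have $y$-value at least one.

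Say that $\A$ \emph{charges} $o$ if $o$ is pending at some $\tau<\delta/2$, it is not useful, and its node is not exceptional. At every such time, the charged pending options have $y$-value at least $1/2$. An option $o$ is pending for a total time of at most $2c(o)$. Integrating over $\tau$ gives
\[
\delta\le8\sum_{o\text{ charged by }\A}c(o)y(o).
\]

\emph{No option is charged three times.}
Suppose that $\A_1,\A_2,\A_3$ charge an option $o$ at a node $v$, and that $\delta(\A_1)$ is the largest of the three values. Let $P_1,P_2,P_3$ be witnesses, and let $\hM^1,\hM^2,\hM^3$ be the maximum members. Since $o$ is not useful, $P_l$ leaves a member of $\A_l$ uncovered. So $v$ is in the outer part of $\hM^l$. As $v$ is not exceptional, $v\in M^1\cap M^2\cap M^3$.

We claim that $v$ is in the boundary of no $\hX\in\A_1$. Suppose that it is, and let $i$ be the pair chosen for $\hM^1$. On the nodes of $M^l$, the map $\hY\mapsto\hM^l\setminus\hY$ keeps the boundary and exchanges the inner part with the far side. By Lemma~\ref{lem.sep}, both
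\[
\hX'=\hM^1\setminus(\hM^2\setminus\hX)\quad\text{and}\quad\hX''=\hM^1\setminus(\hM^3\setminus(\hM^2\setminus\hX))
\]
lie in $\T_i$. Both have $v$ in the boundary. So $v$ lies on one of the fixed paths, and the next node $v'$ on this path is in the far side of both bisets.

Since $v$ is not exceptional for $\A_1$, we have $v'\in M^1$. The biset $\hM^1\setminus\hM^2\in\T_i$ has $v$ in its far side, and hence also $v'$. Thus $v'\in M^2$, and likewise $v'\in M^3$. But then the side of $v'$ is exchanged twice in forming $\hX'$ and three times in forming $\hX''$. It cannot be in both far sides, and the claim follows.

Suppose now that $P_1\cup P_2$ leaves some $\hX\in\A_1$ uncovered. Then $v\in X^+$, and so $v\in X$ by the claim. Take $\hY\in\A_2$ left uncovered by $P_2$. The biset $\hY\setminus\hX\in\A_2$ is also left uncovered by $P_2$, and $v$ is not in its outer part. This contradicts the choice of $P_2$. Hence $P_1\cup P_2$ covers $\A_1$. Since $c_o(P_1\cup P_2)<\delta(\A_1)$, the option $o$ is useful for $\A_1$, a contradiction.
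\end{proof}

\subsection{Few rings suffice}

\begin{lemma}\label{lem.lists}
A randomized polynomial-time procedure gives each $\rho\in R$ a list of at most $\beta$ rings $\A(S)$, with the following guarantees. With probability at least $9/10$, the union of the list of $\rho$ is $\G_\rho$ for every $\rho$. The expected sum of $\delta(\A)$ over all lists is at most $16\beta\Phi$. Here $\beta=O(k^2\log^2d)$ in general, and $\beta=O(k^2)$ if all $\kappa_i$ are equal.
\end{lemma}

\begin{proof}
For pairs $i,j$ belonging to the same $\rho$, say that $j$ is \emph{nested} in $i$ if $s_i\in C_j$ and $t_i\in M_j^*$. Then every member of $\Pc_j$ separates $s_i$ from $t_i$, so $\kappa_i\le\kappa_j$. Each pair is nested in itself.

\emph{The general case.}
Run $\beta$ trials. For each trial and each $\rho$, list $\A(S)$, where $S$ is the set of survivors belonging to $\rho$. Lemma~\ref{lem.pack} gives the bound on the sum of $\delta$. It remains to show that every member of $\G_\rho$ is listed.

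Let $\hX\in\Pc_i$. Call $j$ \emph{bad} if it is nested in $i$, $s_j\notin X$, and $t_j\notin X^*$. If $i$ survives and no bad pair does, then $\hX\in\A(S)$. Indeed, by \eqref{eq.coh}, a survivor $j$ not nested in $i$ has $s_j\in C_i$ or $t_j\in M_i^*$. We will enclose the bad pairs in a set with a short description.

For $j$ nested in $i$, Lemma~\ref{lem.uncross}(i) gives
\begin{equation}\label{eq.sandwich}
t_j\in X^*\ \Rightarrow\ \hX\subseteq\hM_j,\qquad s_j\in X\ \Rightarrow\ \hC_j\subseteq\hX.
\end{equation}
Let $A$ be the set of nodes $t_j\in X^*$ with $j$ nested in $i$, and fix one such pair $j(a)$ for each $a\in A$. By \eqref{eq.nodiff}, we never have both $a\in M_{j(a')}$ and $a'\in M_{j(a)}$. So some $a\in A$ satisfies $|A\cap M_{j(a)}|\le|A|/2$. Record $j(a)$ and replace $A$ by $A\cap M_{j(a)}^+$, which has size at most $|A|/2+k-1$. Do this $\lceil\log_22d\rceil$ times, stopping if $A$ becomes empty. Let $I$ be the set of recorded pairs. The final set $A$ has at most $2k$ nodes.

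Treat the set $A'$ of nodes $s_j\in X$ with $j$ nested in $i$ in the same way. By \eqref{eq.nodiff}, we never have both $a\in C_{j(a')}^*$ and $a'\in C_{j(a)}^*$, and each step replaces $A'$ by $A'\setminus C_{j(a)}$. This gives a set $I'$ of recorded pairs and a final set $A'$ of at most $2k$ nodes. Define
\[
\mathcal J(i,I,I')=\Big\{j\text{ nested in }i:\ t_j\in\bigcap_{l\in I}M_l^+,\ \ s_j\notin\bigcup_{l\in I'}C_l\Big\}.
\]
By \eqref{eq.sandwich}, this set contains every bad pair.

Let $B=A\cup A'\cup\Gamma(\hX)$, with the final sets $A$ and $A'$. It has at most $5k$ nodes. It avoids $s_i$ and $t_i$, since these are removed in the first steps. Moreover, every $j\in\mathcal J(i,I,I')$ has a terminal in $B$. Otherwise $t_j\in X$ and $s_j\in X^*$. Then $\kappa_i\le\kappa_j$ implies $\hX\in\T_{\bar j}$. This gives $\bar\rho_j\in X\cap R=\{\rho\}$, contradicting $\bar\rho_j\notin C_j$.

There are $2^{O(\log^2d)}$ triples $(i,I,I')$. For each triple that arises, fix one such set $B$. By \eqref{eq.prob} and a union bound, $\beta=O(p^{-1}\log^2d)$ trials suffice, with probability $9/10$, to give each triple a trial in which $i$ survives and $U\cap B=\emptyset$. No pair of $\mathcal J(i,I,I')$ survives that trial. So the trial lists every $\hX$ that leads to this triple.

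\emph{Equal connectivities.}
Now $\Pc_j\subseteq\Pc_i$ whenever $j$ is nested in $i$. Repeatedly remove from consideration a pair that is nested in another retained pair. The rings of the retained pairs of $\rho$ still have union $\G_\rho$. Order these pairs by
\[
i\preceq j\iff\hC_i\subseteq\hC_j\text{ and }\hM_i\subseteq\hM_j.
\]
This is a partial order, since two pairs with equal $\hC$ and equal $\hM$ are nested. A chain $S$ is coherent and has $\A(S)=\bigcup_{i\in S}\Pc_i$. It is certified by every trial in which its top element survives.

The retained survivors of $\rho$ in a trial form a chain. Indeed, let $i\ne j$ be two of them, with $s_i\in C_j$. Since $j$ is not nested in $i$, \eqref{eq.coh} gives $t_j\in M_i^*$. Then $i\preceq j$ by Lemma~\ref{lem.uncross}(i).

Run $L=O(p^{-1}\log d)$ trials. By a Chernoff bound, with probability $9/10$ every retained pair survives at least $pL/2$ times. For each $\rho$, view the partial order as an acyclic network with an added source and sink. For each trial, send $2/(pL)$ units along its chain. The resulting flow has value at most $\beta=2/p$, and in the above event it sends at least one unit through every pair.

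By flow integrality, we can round this flow to a random integral flow with the same expectation, rounding its value and the amount on each arc and node up or down. Decompose the integral flow into chains and list their rings. There are at most $\beta$ chains, and in the above event they contain all retained pairs.

Let $n_i$ be the number of trials whose chain has top $i$, and let $\delta_i$ be the maximum of $\delta(\A(S))$ over all chains with top $i$. Lemma~\ref{lem.pack}, applied to each trial, gives $\sum_in_i\delta_i\le16L\Phi$. The expected number of listed chains with top $i$ is $2n_i/(pL)$. The bound $16\beta\Phi$ follows.
\end{proof}

For any non-negative link prices, we can cover a ring $\A(S)$ within twice the minimum price in polynomial time. To see this, regard a biset as a subset of two copies of $V$, one for the inner part and one for the outer part. A ring is then described by the implications between elements that all its members satisfy, together with a source that is always included and a sink that never is. For each $\A(S)\cap\Pc_i$, these implications are read from the residual network of a maximum flow, with the conditions defining $\G_\rho$ and $\A(S)$ added. The implications of $\A(S)$ are those common to all $i\in S$. A link over $uv$ adds the two implications ``$u\in X\Rightarrow v\in X^+$'' and ``$v\in X\Rightarrow u\in X^+$''. A link set is a cover exactly when it creates a path of implications from the source to the sink. A shortest such path gives the required cover.

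\section{Algorithm}\label{sec.alg}

Once $\G_\rho$ is covered, $\rho$ can be deleted from the transversal. The next lemma lets us delete many elements at once.

\begin{lemma}\label{lem.delete}
Given a link set $J_\rho$ covering $\G_\rho$, we can compute a set $N(\rho)\subseteq R\setminus\{\rho\}$ of size at most $2/p$ with the following property. If $\rho\in C_i$ and $\hX\in\T_i$ is not covered by $J_\rho$, then $X\cap N(\rho)\ne\emptyset$.
\end{lemma}

\begin{proof}
For each $i$ with $\rho\in C_i$, let $\hK_i$ be the minimum member of $\T_i$ not covered by $J_\rho$, if there is one. It is not in $\G_\rho$, so $K_i$ contains some $\rho_i\in R\setminus\{\rho\}$.

Scan these bisets in non-decreasing order of $|K_i|+|K_i^+|$. Select a biset if it is compatible with no previously selected one. For the selected bisets, the events ``$s_i,t_i\in U$ and $U\cap\Gamma(\hK_i)=\emptyset$'' in a trial are disjoint, and each has probability at least $p$. So at most $1/p$ bisets are selected. Let $N(\rho)$ consist of $\rho_j$ and $\bar\rho_j$ for the selected $\hK_j$.

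An unselected $\hK_i$ is compatible with an earlier selected $\hK_j$. The hypothesis of Lemma~\ref{lem.uncross}(ii) fails, since $\rho\in C_i$ is not in the inner part of $\hK_i\setminus\hK_j$. If the hypothesis of (iii) holds, then $\bar\rho_j\in C_{\bar j}\subseteq K_i$. Otherwise $\hK_i\cap\hK_j$ is an uncovered member of $\T_i\cup\T_j$, so it equals $\hK_i$ or $\hK_j$. By the scanning order, $\hK_j\subseteq\hK_i$, and $\rho_j\in K_i$. Thus $N(\rho)$ meets every $K_i$.
\end{proof}

\begin{lemma}\label{lem.step}
An augmentation step can be carried out in expected polynomial time at cost $O((\beta+k^2\log\beta)\log d)\cdot\Phi$.
\end{lemma}

\begin{proof}
Start with the set of terminals as $R$, and repeat the following round until $R$ is empty.
\begin{description}
\item[Step 1:] Compute the lists of Lemma~\ref{lem.lists}.
\item[Step 2:] Put each option $o$ into a set $Z$ independently with probability $\min\{1,\mu y(o)\}$, where $\mu=4\ln(10\beta)$.
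\item[Step 3:] With the options of $Z$ made free, cover each listed ring within twice the minimum price. Let $J_\rho$ be the union of the covers for the list of $\rho$. Call $\rho$ \emph{cheap} if $J_\rho$ covers $\G_\rho$ and its price, with $Z$ free, is at most $1280\beta\Phi/|R|$.
\item[Step 4:] If $Z$ has price above $10\mu\Phi$, or fewer than $|R|/4$ elements are cheap, return to Step~1.
\item[Step 5:] Choose a set $R'$ of $\lceil|R|/(16/p+4)\rceil$ cheap elements with $N(\rho)\cap R'=\emptyset$ for all $\rho\in R'$. Buy $Z$ and the sets $J_\rho$ for $\rho\in R'$. Replace $R$ by $R\setminus R'$.
\end{description}

Whether $J_\rho$ covers $\G_\rho$ is checked by computing the bisets $\hK_i$ of Lemma~\ref{lem.delete}.

We first show that Step~4 is passed with probability at least $1/2$. By the definition of $\delta$, a listed ring $\A$ has a cover of price at most $\delta(\A)$, with $Z$ free, except with probability $e^{-\mu/4}=1/(10\beta)$. So a given list contains a failing ring with probability at most $1/10$. More than half of the lists do so with probability at most $1/5$. Each of the following three events has probability at most $1/10$: some list misses a member of its $\G_\rho$; the sum of $\delta$ exceeds $160\beta\Phi$; the price of $Z$ exceeds $10\mu\Phi$. If none of these four events occurs, then at least $|R|/2$ of the sets $J_\rho$ are covers, with total price at most $320\beta\Phi$. At least $|R|/4$ elements are then cheap.

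The set $R'$ exists and is found greedily, because a digraph of out-degree at most $2/p$ is $(4/p+1)$-colorable. To see that $R\setminus R'$ is a transversal, let $\hX\in\T_i$ remain tight, and take $\rho\in C_i\cap R$ as before the purchase. If $\rho\notin R'$, we are done. Otherwise $X$ meets $N(\rho)\subseteq R\setminus R'$ by Lemma~\ref{lem.delete}.

Since $|R'|/|R|=\Omega(1/k^2)$, the round costs $O(\beta+k^2\mu)\Phi\cdot|R'|/|R|$. The ratios $|R'|/|R|$ sum to $O(\log d)$ over all rounds, because initially $|R|\le2d$. When $R$ is empty, no tight biset remains.
\end{proof}

\begin{theorem}\label{thm.main}
The node-connectivity PCNAP admits randomized algorithms, with expected polynomial running time, whose solutions are within the following factors of the value of $\LP$:
\begin{enumerate}
\item[\rm(i)] $O(k^2\log k\log^3(kd))$ for arbitrary requirements;
\item[\rm(ii)] $O(k^2\log^2k\log d)$ if all requirements are equal;
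\item[\rm(iii)] $O(k^3\log k\log d)$ for arbitrary requirements.
\end{enumerate}
\end{theorem}

\begin{proof}
Discard pairs and initialize $w$ as in Section~\ref{sec.lp}. For $\sigma=k,k-1,\ldots,1$, apply an augmentation step with slack $\sigma$ to the remaining pairs of connectivity exactly $r_i-\sigma$. This is the order of augmentation used by Goemans et al.~\cite{GGPSTW}. After step $\sigma$, every remaining pair has connectivity at least $r_i-\sigma+1$. The values $\Phi=4c^*/\sigma$ sum to $O(c^*\log k)$, so Lemma~\ref{lem.step} with $\beta=O(k^2\log^2d)$ gives (i). For equal requirements, all pairs in a step have the same connectivity, and $\beta=O(k^2)$ gives (ii).

For (iii), take $\kappa=0,\ldots,k-1$ in turn. Apply a step with slack one to the pairs whose connectivity is exactly $\kappa$ and below their requirement. Each of these $k$ steps has $\beta=O(k^2)$ and $\Phi=4c^*$.
\end{proof}

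On SNDP instances, the value of $\LP$ is at most that of the standard LP. So Theorems~\ref{thm.gap} and~\ref{thm.main} both apply to both relaxations. The instances of Theorem~\ref{thm.gap} have $d\le k^2$, and we obtain the following.

\begin{corollary}
Let $\eta$ be the infimum of the exponents $a$ for which the integrality gap is at most $k^a\log^{O(1)}(kd)$. Then $\eta=2$ for the standard LP of the node-weighted SNDP and for $\LP$. For the standard LP of the edge-weighted SNDP, $3/2\le\eta\le2$.
\end{corollary}

\section{Conclusion}\label{sec.con}

The standard relaxation for node-connectivity loses a superlinear factor in $k$. For node weights and activation, the loss is quadratic up to factors $k^{o(1)}\log^{O(1)}d$.

For edge weights, the exponent lies between $3/2$ and $2$, and we have not determined it. It is also natural to ask whether a stronger relaxation, or a method that does not compare with the standard LP, achieves a subquadratic dependence on $k$ for node weights.

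\begin{thebibliography}{99}\small
\bibitem{AMS} N.~Alon, A.~Moitra, and B.~Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012. arXiv:1111.0253.
\bibitem{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA} 32, 1946.
\bibitem{Benes} V.~E. Bene\v{s}. Optimal rearrangeable multistage connecting networks. \emph{Bell System Tech. J.} 43, 1964.
\bibitem{CCK} T.~Chakraborty, J.~Chuzhoy, and S.~Khanna. Network design for vertex connectivity. STOC 2008.
\bibitem{CK} J.~Chuzhoy and S.~Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. \emph{Theory of Computing} 8, 2012.
\bibitem{FJW} L.~Fleischer, K.~Jain, and D.~P. Williamson. Iterative rounding 2-approximation algorithms for minimum-cost vertex connectivity problems. \emph{J. Comput. Syst. Sci.} 72, 2006.
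\bibitem{FJ} A.~Frank and T.~Jord\'an. Minimal edge-coverings of pairs of sets. \emph{J. Combin. Theory Ser. B} 65, 1995.
\bibitem{Fukunaga} T.~Fukunaga. Spider covers for prize-collecting network activation problem. arXiv:1310.5422.
\bibitem{GGPSTW} M.~X. Goemans, A.~V. Goldberg, S.~Plotkin, D.~B. Shmoys, \'E.~Tardos, and D.~P. Williamson. Improved approximation algorithms for network design problems. SODA 1994.
\bibitem{Jain} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica} 21, 2001.
\bibitem{KR} P.~Klein and R.~Ravi. A nearly best-possible approximation algorithm for node-weighted Steiner trees. \emph{J. Algorithms} 19, 1995.
\bibitem{KKL} G.~Kortsarz, R.~Krauthgamer, and J.~R. Lee. Hardness of approximation for vertex-connectivity network design problems. \emph{SIAM J. Comput.} 33, 2004.
\bibitem{LN} Y.~Lando and Z.~Nutov. Inapproximability of survivable networks. \emph{Theoret. Comput. Sci.} 410, 2009.
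\bibitem{LMT} Y.~Long, S.~Mahabadi, and J.~Tarnawski. Online vertex connectivity augmentation. arXiv:2611.15669.
\bibitem{Nutov} Z.~Nutov. Approximating minimum-cost connectivity problems via uncrossable bifamilies. \emph{ACM Trans. Algorithms} 9, 2012.
\bibitem{Erratum} Z.~Nutov. Erratum: Approximating minimum-cost connectivity problems via uncrossable bifamilies. \emph{ACM Trans. Algorithms} 14, 2018.
\bibitem{NutovSubset} Z.~Nutov. Approximating subset $k$-connectivity problems. arXiv:1105.4250.
\bibitem{Panigrahi} D.~Panigrahi. Survivable network design problems in wireless networks. SODA 2011.
\end{thebibliography}

\end{document}
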